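\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\NN}{\mathbf N}

\begin{document}

\begin{center}
{\Large\bf Uniqueness in law and global solutions for mass-controlled stochastic reaction--diffusion systems with density-dependent branching noise}\\[0.5cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider reaction--diffusion systems on an interval in which the $i$th species is driven by space-time white noise with coefficient $\sqrt{u_i\gamma_i(u)}$. This is the noise generated by random births and deaths at density-dependent rates. It is degenerate and only H\"older continuous of order $1/2$. Uniqueness for such equations has been known for special coefficients, through duality, and to our knowledge it has remained open in general even for a single equation. We prove uniqueness in law for any number of species, any diffusion coefficients, any locally Lipschitz quasipositive reactions and any locally Lipschitz positive rates $\gamma_i$. Under a triangular control of mass, and also for mass-controlled reactions of less than cubic growth, the solution exists for all time. The proof rests on a weighted estimate for the second derivative of the transition operators of a branching approximation.
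\end{abstract}

\section{Introduction}
Let $I=(0,1)$ and $i\in\{1,\dots,m\}$. We study nonnegative solutions of
\begin{equation}\label{eq:system}
\begin{cases}
\partial_tu_i-d_i\partial_x^2u_i=f_i(u)+\sqrt{u_i\,\gamma_i(u)}\;\dot W_i&\text{in }(0,\infty)\times I,\\
u_i=0\ \text{ or }\ \partial_xu_i=0&\text{on }(0,\infty)\times\partial I,\\
u_i(0,x)=u_{i0}(x),
\end{cases}
\end{equation}
where $d_i>0$, all species obey the same boundary condition, and the $\dot W_i$ are independent space-time white noises.

Milesis and Salins \cite{MS} recently treated systems of this type, in every dimension, with a locally Lipschitz noise coefficient in place of the square root. The earlier theory of Cerrai \cite{Cerrai} required dissipative reactions. They replaced dissipativity by the hypotheses that deterministic models of chemistry and biology actually satisfy \cite{Pierre}. These are polynomial growth, quasipositivity,
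\begin{equation}\label{P}
f_i(v)\ge0\quad\text{whenever }v\in\mathbb R_+^m\text{ and }v_i=0,\tag{P}
\end{equation}
and triangular mass control,
\begin{equation}\label{TMC}
f_1(v)+\dots+f_k(v)\le C(1+v_1+\dots+v_m),\qquad k=1,\dots,m.\tag{TMC}
\end{equation}
The case $k=m$ alone is called mass control and is denoted by (M). Other well-posedness results, for locally Lipschitz or transport noise, can be found in \cite{AGV,AKT,AV}.

A Lipschitz coefficient that preserves positivity produces a variance of order $u_i^2$ near $u_i=0$. Such a noise describes a random environment, but not the randomness of the individuals themselves. If individuals of type $i$ are born and die at per capita rates $B_i(u)$ and $D_i(u)$, the diffusion approximation has drift $u_i(B_i-D_i)$ and variance $u_i(B_i+D_i)$. This is the form \eqref{eq:system}. Equations with square-root noise arise as scaling limits of particle systems \cite{KS,MT}, and they have function-valued solutions only in one space dimension.

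Solutions of \eqref{eq:system} can be constructed by compactness. The difficulty is uniqueness, and it is already present in the scalar equation
\begin{equation}\label{eq:scalar}
\partial_tu=\partial_x^2u+\sqrt{u\,\gamma(u)}\;\dot W .
\end{equation}
For constant $\gamma$ the solution is the density of super-Brownian motion \cite{KS,Perkins}. Its law is identified by duality, and drifts proportional to $u$ can be added by Dawson's Girsanov theorem \cite{Dawson}. Dual processes also exist for power coefficients \cite{Mytnik}, for certain analytic coefficients \cite{AT}, and for Wright--Fisher noise with a class of drifts \cite{BMS}. As Mytnik and Perkins point out in \cite{MP}, these arguments break down for a general state-dependent branching rate.

The methods that do not use duality stop short of \eqref{eq:scalar}. Pathwise uniqueness holds for coefficients that are H\"older continuous of order greater than $3/4$ \cite{MP}, and this exponent is sharp for signed solutions \cite{MMP}. Han's coupling method \cite{Han} needs the same exponent and a nondegenerate noise. The results of \cite{JXY,MX} concern rates that depend on the solution through its distribution function, and not through its local density. Moreover, pathwise uniqueness can fail for super-Brownian motion with immigration \cite{Chen}, so uniqueness in law is the natural goal. For the finite-dimensional analogue of \eqref{eq:system} it was proved by Athreya, Barlow, Bass and Perkins \cite{ABBP}; see also \cite{BP}.

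In this paper we prove that \emph{the solution of \eqref{eq:system} is unique in law for every locally Lipschitz $f$ satisfying \eqref{P} and every locally Lipschitz $\gamma$ with positive components} (Theorem \ref{thm:unique}). As far as we know this is new even for \eqref{eq:scalar}. We then show that the solution is global under the hypotheses on the reactions used in \cite{MS}, and also under (M) for reactions of less than cubic growth (Theorem \ref{thm:global}). That second step uses standard ideas. The new content of the paper is the uniqueness theorem.

Let us say precisely what a solution is. Let $G_i$ be the heat kernel of $d_i\partial_x^2$ on $I$. A solution consists of a filtered probability space, white noises $W_i$, and a nonnegative, continuous, adapted field $u$ on $[0,\tau_\infty)\times\overline I$ such that
\begin{align*}
u_i(t,x)=\int_IG_i(t,x,y)u_{i0}(y)dy&+\int_0^t\!\!\int_IG_i(t-s,x,y)f_i(u(s,y))\,dyds\\
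&+\int_0^t\!\!\int_IG_i(t-s,x,y)\sqrt{u_i\gamma_i(u)}(s,y)\,W_i(dyds)
\end{align*}
up to each time $\tau_\Lambda=\inf\{t:\max_{i,x}u_i(t,x)\ge\Lambda\}$. Here $\tau_\infty=\sup_\Lambda\tau_\Lambda$. Uniqueness in law means that all solutions give the same law to $u(\cdot\wedge\tau_\Lambda)$ for every $\Lambda$. The solution is global if $\Pp(\tau_\infty=\infty)=1$.

We compare an arbitrary solution with a scheme in which the rates are frozen during steps of length $h$. For $\theta$-H\"older states, the error is $h^{\theta/2}$ times the second derivative of the transition operator $F$ of the scheme. We will bound this derivative by $Ch^{-\theta/4}$. The perturbation argument that works in finite dimensions does not give such a bound: two derivatives cost at least $t^{-3/2}$, while freezing the coefficients gains only $t^{1/4}$. We use three observations instead.
\begin{enumerate}
\item A particle added to the initial state founds an almost independent family. Conditionally on that family, the rest of the population is a scheme of the same kind with shifted coefficients. One derivative can therefore be paid for by the survival probability of the family, and the other by an inductive bound that holds for all shifts.
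\item The main error in this decomposition is proportional to $u\,D^2F$. It is small where $u$ is small. Where $u$ is not small the noise is nondegenerate, and a change of measure shows that $D^2F$ is smaller than its scaling suggests.
\item What remains is a loss of $\log(1/h)$. This is harmless on a time interval whose length is a small power of $h$. One such interval suffices, because the estimate holds for all bounded measurable test functions.
\end{enumerate}
Differentiating a branching semigroup through its Poisson representation is an idea from \cite{ABBP,BP}. Removing a perturbation by a change of measure is the classical Bismut argument, and a related use of it appears in \cite{Han}.

Section \ref{sec:assumptions} lists the assumptions. Section \ref{sec:aux} introduces the scheme and derives the formulas for its derivatives. Section \ref{sec:main} contains the second derivative estimate and the two theorems.

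\section{Notational remarks}
We regard $u=(u_1,\dots,u_m)$ as a single function on $E=\{1,\dots,m\}\times I$, and from now on $x,y$ denote points of $E$. For such a function, $\gamma(u)$ is the function $(i,x')\mapsto\gamma_i(u_1(x'),\dots,u_m(x'))$.

Let $\M$ be the space of finite nonnegative measures on $E$. Functions are identified with densities. We write $\langle\mu,\phi\rangle=\int\phi\,d\mu$, we write $|\mu|$ for the total variation, and $\|\mu\|$ for the supremum norm of the density, which is infinite if there is no density. The space $C^\theta$ consists of the $\theta$-H\"older functions on $E$, required to vanish on the boundary in the Dirichlet case. For $F:\M\to\mathbb R$ we set
\[
D_xF(\mu)=\lim_{\lambda\downarrow0}\lambda^{-1}\big(F(\mu+\lambda\delta_x)-F(\mu)\big).
\]
The functions $x\mapsto D_xF(\mu)$ and $x\mapsto D_xD_xF(\mu)$ are denoted by $DF(\mu)$ and $D^2F(\mu)$.

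\section{Assumptions}\label{sec:assumptions}
\begin{assumption}[Initial data]\label{A1}
$u_0\ge0$ and $u_0\in C^\theta$ for some $\theta>0$. Without loss of generality $\theta\le2/5$.
\end{assumption}

\subsection{Assumptions on $f$}
\begin{assumption}[Locally Lipschitz and quasipositive]\label{A2}
$f:\mathbb R_+^m\to\mathbb R^m$ is locally Lipschitz and satisfies \eqref{P}.
\end{assumption}
The next assumption is used only for global existence.
\begin{assumption}[Mass control]\label{A3}
One of the following holds.
\begin{enumerate}
\item[(a)] $f$ satisfies \eqref{TMC} and has polynomial growth.
\item[(b)] $f$ satisfies \textup{(M)}, and $f_i(v)\le C(1+v_1+\dots+v_m)^\kappa$ for all $i$ and some $\kappa\in[1,3)$.
\end{enumerate}
\end{assumption}

\subsection{Assumptions on $\gamma$}
\begin{assumption}[Locally Lipschitz and positive]\label{A4}
Each $\gamma_i:\mathbb R_+^m\to(0,\infty)$ is locally Lipschitz.
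\end{assumption}
The last assumption is again used only for global existence.
\begin{assumption}[Growth]\label{A5}
$v_i\gamma_i(v)\le C(1+v_1+\dots+v_m)^2$ for all $i$.
\end{assumption}

\subsection{Examples}
\begin{enumerate}
\item The predator--prey model with its birth and death noise has
\[
f_1=u_1(\alpha_1-u_2),\quad f_2=u_2(u_1-\alpha_2),\quad\gamma_1=\alpha_1+u_2,\quad\gamma_2=u_1+\alpha_2,
\]
with $\alpha_1,\alpha_2>0$. It satisfies Assumptions \ref{A2}--\ref{A5}.
\item The Brusselator satisfies Assumption \ref{A3}(a). The mass-action reactions $A+B\rightleftharpoons C$ and $A+B\rightleftharpoons C+D$ satisfy Assumption \ref{A3}(b).
\item Let $\sigma_i$ be locally Lipschitz and vanish on $\{v_i=0\}$, as in \cite{MS}. Adding an independent white noise $\sigma_i(u)\dot W_i'$ to the $i$th equation amounts to adding $\sigma_i^2/v_i$ to $\gamma_i$. This function is locally Lipschitz, because $\sigma_i/v_i$ is locally bounded. Such environmental noise is therefore covered too.
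\end{enumerate}

\section{Auxiliary results}\label{sec:aux}
\subsection{Truncation and moment bounds}
Fix $\Lambda>0$. Let $\pi(v)=(v_i\wedge\Lambda)_i$, and let $c$ be a Lipschitz constant of $f$ on $[0,\Lambda]^m$. Until the end of Section \ref{sec:unique} we replace $\gamma$ by $\gamma\circ\pi$, and we put
\[
b_i(v)=f_i(\pi(v))+c\,(v_i\wedge\Lambda).
\]
Then $b$ and $\gamma$ are bounded and globally Lipschitz, $\inf\gamma_i>0$, and $b_i\ge0$ by \eqref{P}. Let $S_t$ be the semigroup generated by $d_i\partial_x^2-c$ on the $i$th copy of $I$. Its kernel $p_t$ is symmetric and sub-Markovian. It vanishes between different copies, and within one copy
\[
p_t(x,y)\le Ct^{-1/2}e^{-|x-y|^2/(Ct)},\qquad t\le1.
\]

We call a nonnegative adapted field $X$ an \emph{$(a,\beta)$-process} if
\[
X_t=S_tX_0+\int_0^tS_{t-s}\beta_s\,ds+Z_t,\qquad Z_t=\int_0^t\!\!\int_Ep_{t-s}(\cdot,y)\,M(dyds),
\]
where $M$ is a continuous orthogonal martingale measure with intensity $a_s(y)\,dyds$. The \emph{truncated equation} as for a $(\gamma(X)X,b(X))$-process. Up to the time $\tau_\Lambda$ it is equivalent to \eqref{eq:system}.

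\begin{lemma}\label{lem:moments}
Let $X$ be an $(a,\beta)$-process with $a\le C_*X$ and $|\beta|\le C_*$ pointwise. Let $0<r\le t\le1$ and $X_0=u+\mu$, where $\|u\|\le R$ and $|\mu|\le r^2$. Then for every $p\ge1$,
\begin{equation}\label{eq:moments}
\E\sup_{r\le s\le t}\|X_s-S_su\|^p\le C(p,R,C_*)\,t^{p/5}.
\end{equation}
If $\mu=0$, one may take $r=0$. If also $u\in C^\theta$, then the norm of $X$ in the parabolic H\"older space $C^{\theta/2,\theta}$, on any bounded time interval, has all moments bounded in terms of $\|u\|_{C^\theta}$ and $C_*$.
\end{lemma}
\begin{proof}
Put $m_p(s)=\sup_x\|X_s(x)\|_{L^p(\Omega)}$. Then $m_1(s)\le C(1+r^2s^{-1/2})$. By the BDG and Minkowski inequalities,
\[
\|Z_s(x)\|_{L^{2p}(\Omega)}^2\le C\int_0^s(s-s')^{-1/2}m_p(s')\,ds'.
\]
Doubling $p$ repeatedly, we get $m_p(s)\le C(1+r^2s^{-1/2})$ and $\|Z_s(x)\|_{L^p(\Omega)}^2\le C(\sqrt s+r^2)$ for all $p$.

For $s\ge r$, the noise before time $r/2$ contributes $S_{s-r/2}Z_{r/2}$. Its supremum norm is at most $Cr^{-1/(2p)}\|Z_{r/2}\|_{L^p(E)}$, whose $p$th moment is $O(r^{p/5})$ when $p\ge10$. After time $r/2$ the intensity has bounded moments. The remaining part of $Z$ therefore has increments of size $C(|s-s'|^{1/4}+|x-x'|^{1/2})$ in every $L^p(\Omega)$, and Kolmogorov's criterion applies. The drift and $S_s\mu$ contribute at most $Ct$. When $\mu=0$ there is no need to split at $r/2$, and the same argument gives the last two claims.
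\end{proof}

\subsection{Branching processes}
By \emph{data} we mean a pair $(g,q)$ of Borel functions of $(s,x)$, piecewise constant in $s$, with
\[
1\wedge\inf\gamma\le g\le1\vee\sup\gamma,\qquad0\le q\le\sup b.
\]
We use the following standard facts about superprocesses with immigration \cite{KS,Li,Perkins}. For given data there is a Markov $(gX,q)$-process on $\M$, with continuous density at positive times. Its transition operators satisfy
\begin{equation}\label{eq:laplace}
\begin{gathered}
Q_{s,t}e^{-\langle\cdot,\phi\rangle}(\mu)=\exp\Big(-\langle\mu,V_s\rangle-\int_s^t\langle q_r,V_r\rangle dr\Big),\\
V_s=S_{t-s}\phi-\frac12\int_s^tS_{r-s}(g_rV_r^2)\,dr,
\end{gathered}
\end{equation}
for bounded Borel $\phi\ge0$. If $X_s=\mu$, then $X_t$ is the sum of two independent parts. The law of the first does not depend on $\mu$, and it vanishes if $q=0$. The second is the sum of the atoms, called \emph{clusters}, of a Poisson measure on $\M\setminus\{0\}$ with intensity $\int N_x^{s,t}\,\mu(dx)$. Moreover
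\begin{equation}\label{eq:cluster}
N_x^{s,t}(\M)\le\frac C{t-s},\qquad\int w\,N_x^{s,t}(dw)=p_{t-s}(x,\cdot).
\end{equation}
Apply \eqref{eq:moments} with $q=0$ and initial state $(t-s)^2\delta_x$, and restrict to the event that there is exactly one cluster. This gives
\begin{equation}\label{eq:clustermoment}
\int\|w\|^p\,N_x^{s,t}(dw)\le C_p(t-s)^{p/5-2}.
\end{equation}

A \emph{Poisson functional} is a function $F(\mu)=\E\,\Phi(\Sigma)$. Here $\Phi$ is bounded and Borel, and $\Sigma$ is the sum of the atoms of a Poisson measure on $\M$ or $\M^2$ with intensity $\int N_x\,\mu(dx)$, where the total masses of the measures $N_x$ are bounded by some $\nu<\infty$. Expanding the Poisson sum gives
\begin{equation}\label{eq:poisson}
D_xF(\mu)=\int\E\big[\Phi(\Sigma+\zeta)-\Phi(\Sigma)\big]N_x(d\zeta).
\end{equation}
This is again a Poisson functional. Hence
\[
|D_xF|\le2\nu\sup|\Phi|,\qquad|D_yD_xF|\le4\nu^2\sup|\Phi|.
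\]
The same expansion shows that $F(\mu+w)-F(\mu)=\int_0^1\langle w,DF(\mu+\lambda w)\rangle d\lambda$.

For bounded Borel $\Phi$, the function $Q_{s,t}\Phi$ is a Poisson functional with $\nu\le C/(t-s)$. If $F$ is a Poisson functional and $H=Q_{s,t}F$, we obtain
\begin{align}
D_xH(\mu)&=\E\int\!\!\int_0^1\langle w,DF(X_t+\lambda w)\rangle\,d\lambda\,N_x^{s,t}(dw),\label{eq:transfer1}\\
D_yD_xH(\mu)&=\E\iint\!\!\int_0^1\!\!\int_0^1\langle w\otimes w',D_\cdot D_\cdot F(X_t+\lambda w+\lambda'w')\rangle\notag\\
&\hspace{10em}d\lambda\,d\lambda'\,N_x^{s,t}(dw)N_y^{s,t}(dw').\label{eq:transfer2}
\end{align}
By \eqref{eq:cluster}, uniform bounds on the first two derivatives of $F$ pass to $H$.

\begin{lemma}[Duhamel formula]\label{lem:duhamel}
Let $F$ be a Poisson functional and let $H_s=Q_{s,t}F$ for data $(g,q)$. Let $Y$ be an $(a,\beta)$-process on $[t',t]$ with deterministic initial state and $\E\int_{t'}^t(|a_s|+|\beta_s|)ds<\infty$. Then
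\[
\E F(Y_t)-H_{t'}(Y_{t'})=\E\int_{t'}^t\Big\{\langle\beta_s-q_s,DH_s(Y_s)\rangle+\tfrac12\langle a_s-g_sY_s,D^2H_s(Y_s)\rangle\Big\}ds .
\]
\end{lemma}
\begin{proof}
If the function $\Phi$ defining $F$ is a Laplace exponential, then $F=e^{-\langle\cdot,\phi\rangle}$ for some bounded $\phi\ge0$. In this case $H_s$ is given by \eqref{eq:laplace}, $DH_s=-V_sH_s$ and $D^2H_s=V_s^2H_s$. The stochastic Fubini theorem gives
\[
d\langle Y_s,V_s\rangle=\langle\beta_s,V_s\rangle ds+\tfrac12\langle g_sY_s,V_s^2\rangle ds+\int_EV_s\,M(dyds),
\]
and the claim follows from It\^o's formula. By \eqref{eq:poisson}--\eqref{eq:transfer2}, both sides of the identity are linear in $\Phi$ and continuous under bounded pointwise convergence. The monotone class theorem finishes the proof.
\end{proof}

\subsection{The scheme}
Let $h>0$ be small. Let $O(\mu,\cdot)$ be the law at time $h$ of the branching process with data $(1,0)$ started from $\mu$. Note that
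\begin{equation}\label{eq:additive}
O(\mu+\mu',\cdot)=O(\mu,\cdot)*O(\mu',\cdot).
\end{equation}
A \emph{shift} is a sequence $z=(z_n)_{n\ge0}$ of bounded continuous nonnegative functions on $E$. The \emph{$z$-scheme} $X$ evolves as follows. At time $nh$, use fresh randomness to draw an \emph{observation} $\xi=\widetilde X_n$ with law $O(X_{nh},\cdot)$. Then run the branching process for a time $h$ with the data
\begin{equation}\label{eq:data}
(g^\xi_s,q^\xi_s)=
\begin{cases}
(1,0),&nh<s\le nh+h^2,\\
(\gamma(\xi+z_n),b(\xi+z_n)),&nh+h^2<s\le(n+1)h.
\end{cases}
\end{equation}
We call the first of these intervals \emph{idle}. The random observation and the idle interval make the scheme smooth in its initial state, as we now explain.

Write $\E^z_\mu$ for the expectation when $X_0=\mu$. A \emph{value function of horizon $t\ge h^2$} is a function
\[
F(\mu)=\E^z_\mu\,\Phi(X_t,\widetilde X_n),\qquad nh<t\le(n+1)h,
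\]
where $z$ is any shift and $\Phi$ is Borel with $|\Phi|\le1$. By the Markov property, $F$ is also a value function of every smaller horizon $t'\ge h^2$. Taking $t'=h^2$ shows that $F$ is a Poisson functional. Indeed, $(X_{h^2},\widetilde X_0)$ is the sum of the atoms of a Poisson measure with intensity $\int J_x\,\mu(dx)$, where $J_x$ is a measure on $\M^2$ of mass at most $Ch^{-2}$. Hence
\begin{equation}\label{eq:crude}
|D_xF|\le Ch^{-2},\qquad|D_yD_xF|\le Ch^{-4}\qquad\text{on all of }\M.
\end{equation}
For a possibly unbounded function $\Xi$ of $(X_t,\widetilde X_n)$, a term-by-term comparison of the Poisson sums gives, for $0<\lambda\le h^4$,
\begin{equation}\label{eq:crude2}
\lambda^{-1}\big|\E^z_{\mu+\lambda\delta_y}\Xi-\E^z_\mu\Xi\big|\le Ch^{-4}\big(\E^z_\mu|\Xi|+\E^z_{\mu+h^4\delta_y}|\Xi|\big).
\end{equation}

Given a value function $F$ of horizon $t$, let $F_n(\mu)$ be the expectation of $\Phi$ when the scheme is restarted from $\mu$ at time $nh$. Thus $F_0=F$, and $F_n$ is a value function of horizon $t-nh$. For $s$ in the $n$th step, put $H^\xi_s=Q_{s,(n+1)h}F_{n+1}$ with the data \eqref{eq:data}. Then
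\begin{equation}\label{eq:recursion}
F_n(\mu)=\int H^\xi_{nh}(\mu)\,O(\mu,d\xi).
\end{equation}

\subsection{Scales and weights}
Fix $R\ge1$ and a reference state $u^*\ge0$ with $\|u^*\|_{C^\theta}\le R$. Define
\[
T=h^{\theta/8},\qquad\rho=T^{\theta/8},\qquad\delta=\rho^2,\qquad\omega=\frac{\rho}{\rho+u^*},
\]
and, for integers $0\le j\le1/\rho$,
\[
\U_j=\{u\in\M:\|u-u^*\|\le j\delta\}.
\]
Since $\theta\le2/5$,
\begin{equation}\label{eq:scales}
T^{1/5}\le T^{\theta/2}=\delta^2,\qquad T^{1/4}\le\rho^5 .
\end{equation}

From now on $h$ is sufficiently small. Constants may depend on $R$, $\theta$ and the truncated coefficients, but not on $h$, $u^*$, $j$, the shift, or $\Phi$. A quantity is \emph{negligible} if it is $O(h^p)$ for every $p$, with the same uniformity.

The weight has the following properties, for $s\le T$ and $v\in\U_j$:
\begin{equation}\label{eq:weight}
\rho\le C\omega\le C,\qquad S_s\omega\le C\omega,\qquad v\,\omega\le\rho,\qquad\one_{\{v<\rho\}}\le3\omega .
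\end{equation}
The second follows from $\omega(y)\le\omega(x)(1+R|x-y|^\theta/\rho)$, valid within each copy of $I$. The last two follow from $|v-u^*|\le\rho$. By the first, a negligible term can always be absorbed in $\omega$.

We say that $F$ has \emph{bounds $(K_1,K_2)$ on $\U_j$}, where $K_1,K_2\ge1$, if for all $u\in\U_j$ and $x,y\in E$,
\[
|D_yF(u)|\le K_1,\qquad|D_yD_xF(u)|\le K_2\,\omega(y).
\]

\begin{lemma}\label{lem:confine}
\begin{enumerate}
\item[(a)] Start a scheme, a branching process, or a solution of the truncated equation from $u+\mu$, where $u\in\U_j$ and $|\mu|\le h^4$. Outside an event of negligible probability, its values at times $h^2\le s\le T$ and its observations up to time $T$ lie in $\U_{j+1}$. If $\mu=0$, the times $s\le h^2$ may be included.
\item[(b)] If $F_{n+1}$ has bounds $(K_1,K_2)$ on $\U_{j+3}$, then $H^\xi_s$ has bounds $(CK_1,CK_2)$ on $\U_j$, for every $\xi$ and every $s$ in the $n$th step.
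\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $\|S_su-u^*\|\le j\delta+Cs^{\theta/2}\le(j+\frac12)\delta$ for $s\le2T$. By Lemma \ref{lem:moments} and \eqref{eq:scales}, a fluctuation larger than $\delta/2$ has probability at most $C_p\delta^p$ for every $p$. Each observation is the value, at a time at most $2T$, of a process to which Lemma \ref{lem:moments} applies. There are at most $1/h$ observations.

(b) Use \eqref{eq:transfer1} and \eqref{eq:transfer2}. If $X_t\in\U_{j+1}$ and $\|w\|,\|w'\|\le\delta$, the derivatives of $F_{n+1}$ are evaluated in $\U_{j+3}$. By \eqref{eq:cluster}, this part contributes at most $K_1$ and $K_2\sup_{r\le h}S_r\omega(y)\le CK_2\omega(y)$, respectively. The rest is negligible by \eqref{eq:crude} and part (a), because \eqref{eq:clustermoment} shows that $\int|w|\one_{\{\|w\|>\delta\}}N_x^{s,t}(dw)$ is negligible, uniformly in $t-s\le h$.
\end{proof}

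\subsection{The effect of one additional particle}
Fix a shift $z$. Let $w$ be the branching process with data $(g^{u^*}_s,0)$, and let $\widetilde w_n$ be observations of it. The data are deterministic. So if $w_0=\lambda\delta_x$, then from time $h^2$ on, the trajectory $(w,\widetilde w)$ is the sum of the atoms of a Poisson measure with intensity $\lambda\NN_x$. Here $\NN_x$ is the finite measure on trajectories obtained by distributing $(w_{h^2},\widetilde w_0)$ according to $J_x$. By \eqref{eq:cluster},
\begin{equation}\label{eq:N}
\NN_x(w_s\ne0)\le C/s,\qquad\int(|w_s|+|\widetilde w_n|)\,d\NN_x\le2 .
\end{equation}
Let $W$ be the supremum of $\|w_s\|$ over $h^2\le s\le T$ and of $\|\widetilde w_n\|$ over $nh\le T$. The argument for \eqref{eq:clustermoment}, with $\lambda=h^4$, gives $\int W^pd\NN_x\le C_ph^{-5}T^{p/5}$. Hence
\begin{equation}\label{eq:W}
\int W\one_{\{W>\delta\}}\,d\NN_x\quad\text{is negligible}.
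\end{equation}

\begin{lemma}\label{lem:particle}
Let $F$ be a value function with shift $z$ and horizon at least $(k+1)h$, where $h\le kh\le T$. For every $u\in\M$,
\begin{equation}\label{eq:particle}
D_xF(u)=\int\Big\{\E_u^{z+\widetilde w}\big[F_k(X_{kh}+w_{kh})-F_k(X_{kh})\big]+\int_{h^2}^{kh}\E_u^{z+\widetilde w}\Psi_s\,ds\Big\}\,d\NN_x .
\end{equation}
Here, for $s$ in the $n$th step, with $\xi=\widetilde X_n$ and $\xi'=\widetilde X_n+\widetilde w_n$,
\begin{align*}
\Psi_s={}&\tfrac12\big\langle(g_s^{\xi'}-g_s^{u^*})w_s,D^2H_s^{\xi'}(X_s+w_s)\big\rangle
+\tfrac12\big\langle(g_s^{\xi'}-g_s^{\xi})X_s,D^2H_s^{\xi}(X_s)\big\rangle\\
&+\big\langle q_s^{\xi'}-q_s^{\xi},DH_s^\xi(X_s)\big\rangle .
\end{align*}
The symbols $g$, $q$ and $H$ refer to the original shift $z$.
\end{lemma}
\begin{proof}
Start $w$ from $\lambda\delta_x$. Conditionally on $(w,\widetilde w)$, let $X$ be the $(z+\widetilde w)$-scheme started from $u$. During the $n$th step, $X$ is then a $(g^{\xi'}X,q^{\xi'})$-process, and its martingale measure is orthogonal to that of $w$. Hence $X+w$ is a $(g^{\xi'}X+g^{u^*}w,q^{\xi'})$-process. Given the past at time $nh$, the observation $\xi$ has law $O(X_{nh},\cdot)$. By \eqref{eq:additive}, $\xi'$ has law $O(X_{nh}+w_{nh},\cdot)$.

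In each step, condition on the past and on the observations. Apply Lemma \ref{lem:duhamel} once to $X+w$ with $H^{\xi'}$, and once to $X$ with $H^\xi$. Average using \eqref{eq:recursion}, sum over $n<k$, and subtract. The result is
\[
F(u+\lambda\delta_x)-F(u)=\E\big[F_k(X_{kh}+w_{kh})-F_k(X_{kh})\big]+\E\int_0^{kh}\Psi_s\,ds .
\]
The function $\Psi_s$ vanishes in the idle intervals, in particular for $s\le h^2$. It also vanishes if $w_s=\widetilde w_n=0$, and \eqref{eq:crude} gives
\begin{equation}\label{eq:Psicrude}
|\Psi_s|\le Ch^{-4}W(1+|X_s|).
\end{equation}
Now expand according to the number of atoms that make up $(w,\widetilde w)$. The term with no atom is zero, and the terms with two or more atoms are $O(\lambda^2)$. Dividing by $\lambda$ and letting $\lambda\to0$ gives \eqref{eq:particle}.
\end{proof}

The next lemma expresses the additional smoothing at points where $u^*$ is large compared with $\rho$.

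\begin{lemma}\label{lem:hide}
\begin{enumerate}
\item[(a)] For all data, $h^2\le t\le T$, $|\Phi|\le1$ and $u\in\U_j$ with $j+1\le1/\rho$,
\[
|D_yQ_{0,t}\Phi(u)|\le C\omega(y)/t .
\]
\item[(b)] Let $F$ be a value function of horizon at least $\ell+h$, where $\ell=kh\le T$ and $k\ge1$. Suppose that $F_1,\dots,F_k$ have bounds $(K_1,K_2)$ on $\U_{j+5}$. Then on $\U_j$,
\[
|D_yF|\le C\ell^{-3/4}\rho^{-1/2}+C(K_1+\ell K_2)\,\omega(y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with (b). Let $X$ be the scheme started from $u\in\U_j$, with martingale measure $M$ of intensity $a=g^\xi X$. For small $\lambda>0$ and $0<s\le\ell$, set
\[
\phi_s=\lambda(1-s/\ell)\,p_s(y,\cdot),\qquad\iota_s=\lambda\,p_s(y,\cdot)/\ell .
\]
Then $\phi_s=S_s(\lambda\delta_y)-\int_0^sS_{s-r}\iota_r\,dr$ and $\phi_\ell=0$. Let $\widehat\Pp$ be the measure whose density is the stochastic exponential of $\iint\iota\,\one_{\{X\ge\rho\}}\,a^{-1}dM$. The quadratic variation of this martingale is at most
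\[
\frac{C\lambda^2}{\rho\,\ell^2}\int_0^\ell\!\!\int_Ep_s(y,x)^2\,dxds\le C\lambda^2\rho^{-1}\ell^{-3/2}.
\]
So for small $\lambda$ the density is within $C\lambda\ell^{-3/4}\rho^{-1/2}$ of $1$ in $L^2(\Pp)$. It follows that
\begin{equation}\label{eq:girsanov}
|\widehat\E F_k(X_\ell)-F(u)|\le C\lambda\,\ell^{-3/4}\rho^{-1/2}.
\end{equation}
It also follows that events of negligible probability under $\Pp$ remain so under $\widehat\Pp$. The conditional laws of the observations are unchanged.

Under $\widehat\Pp$, the process $X$ has the additional drift $\iota\one_{\{X\ge\rho\}}$. Thus $Y=X+\phi$ is a $(g^\xi X,\,q^\xi-\iota\one_{\{X<\rho\}})$-process with $Y_0=u+\lambda\delta_y$ and $Y_\ell=X_\ell$. Draw $\widetilde\phi_n$ with law $O(\phi_{nh},\cdot)$, independently of everything else. Then $\xi'=\xi+\widetilde\phi_n$ is an observation of $Y_{nh}$, and $\E|\widetilde\phi_n|\le\lambda$. By Lemma \ref{lem:duhamel} and \eqref{eq:recursion},
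\begin{align*}
\widehat\E F_k(X_\ell)-F(u+\lambda\delta_y)=\widehat\E\int_0^\ell\Big\{&\tfrac12\big\langle(g^\xi_s-g^{\xi'}_s)X_s-g_s^{\xi'}\phi_s,D^2H_s^{\xi'}(Y_s)\big\rangle\\
&+\big\langle q_s^\xi-q_s^{\xi'}-\iota_s\one_{\{X_s<\rho\}},DH_s^{\xi'}(Y_s)\big\rangle\Big\}ds .
\end{align*}
We have $\|\phi_s\|\le\delta$ unless $s\le C\lambda^2/\delta^2$, and those times contribute $o(\lambda)$. The event $X_s\notin\U_{j+1}$ contributes $\lambda$ times a negligible quantity. This follows from \eqref{eq:crude}, Lemmas \ref{lem:moments} and \ref{lem:confine}(a), and the independence of $\widetilde\phi_n$.

In the remaining case $Y_s\in\U_{j+2}$, where $H_s^{\xi'}$ has bounds $(CK_1,CK_2)$. Since $\gamma$ and $b$ are Lipschitz, \eqref{eq:weight} bounds the integrand by
\[
CK_2\big(\rho|\widetilde\phi_n|+\lambda\omega(y)\big)+CK_1\big(|\widetilde\phi_n|+\lambda\omega(y)/\ell\big).
\]
As $\ell\le\rho\le C\omega$, its expected time integral is at most $C\lambda(\ell K_2+K_1)\omega(y)$. Combining this with \eqref{eq:girsanov} and letting $\lambda\to0$ proves (b).

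For (a), repeat the argument with the branching process in place of the scheme, with $H_s=Q_{s,t}\Phi$ and $\ell=\rho t$. There are no observations, so only the terms containing $\phi$ and $\iota$ appear. For $s\le\ell$ we have $|DH_s|\le C/t$ and $|D^2H_s|\le C/t^2$ on all of $\M$. We obtain
\[
|D_yQ_{0,t}\Phi(u)|\le C(\rho t)^{-3/4}\rho^{-1/2}+C\rho/t+C\omega(y)/t .
\]
By \eqref{eq:scales} the first term is at most $C\rho/t$, and $\rho\le C\omega$.
\end{proof}

\section{Main results}\label{sec:main}
\subsection{The second derivative estimate}
\begin{proposition}\label{prop:key}
For all sufficiently small $h$, every value function of horizon at least $T$ has bounds $(C/T,\,C/T^2)$ on $\U_4$.
\end{proposition}
\begin{proof}
We will choose constants $L,A,B$ independent of $h$, with $L$ a multiple of $4$. Let $\mathcal H(t_0,j)$ be the statement that every value function of horizon $t\in[h^2,t_0]$, with any shift, satisfies on $\U_j$
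\begin{equation}\label{eq:hyp}
|D_yF|\le\frac{A\,\omega(y)}t,\qquad\text{and if }t\ge h,\qquad|D_yD_xF|\le\frac{B\,\omega(y)}{t^2}.
\end{equation}
In this proof, $C$, $C_0$, $C_1$ and $C_2$ do not depend on $L$, $A$ or $B$.

\emph{Step 1: short horizons.} For $h^2\le t\le h$ we have
\[
F(u)=\int Q^\xi_{0,t}[\Phi(\cdot,\xi)](u)\,O(u,d\xi),
\]
where $Q^\xi$ has the data \eqref{eq:data}. The state $u$ appears twice, each time as the starting point of a branching process. The product rule and Lemma \ref{lem:hide}(a) give $|D_yF|\le C\omega(y)/t$.

If $t=h$, the product rule and \eqref{eq:poisson} express $D_xF$ as a superposition of functions of the same form, with total weight at most $C/h$. Hence $|D_yD_xF|\le C\omega(y)/h^2$. A value function of horizon $t\ge h$ is also one of horizon $h$. Therefore $\mathcal H(Lh,j_0)$ holds with $j_0=\lfloor1/\rho\rfloor-1$, provided that
\begin{equation}\label{eq:choice1}
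A\ge C_0L,\qquad B\ge C_0L^2 .
\end{equation}

\emph{Step 2: the second derivative.} Suppose that $\mathcal H(t_0,j)$ holds, where $t_0=2^{k'}Lh\le T$ for some integer $k'\ge0$. Let $F$ be any value function of horizon at least $t_0/2$. We claim that on $\U_{j-5}$,
\begin{equation}\label{eq:step2}
|D_xF|\le\frac{C_1}{t_0},\qquad|D_yD_xF|\le\frac{C_1A\,\omega(y)}{t_0^2}.
\end{equation}
We use Lemma \ref{lem:particle} with $kh=t_0/4$. The functions $F_1,\dots,F_k$ are value functions of horizon $t_0/4$. By \eqref{eq:hyp} and Lemma \ref{lem:confine}(b), all the $H_s^\xi$ have bounds $(CA/t_0,CB/t_0^2)$ on $\U_{j-3}$.

For $s$ in the $n$th step, let $\Gamma_s$ be the event that $X_s,\widetilde X_n\in\U_{j-4}$ and $W\le\delta$. On $\Gamma_s$ we have $X_s+w_s\in\U_{j-3}$, and
\[
|g_s^{\xi'}-g_s^{u^*}|\le C\rho,\qquad X_s\,\omega\le\rho\qquad\text{pointwise}.
\]
Moreover, $g_s^{\xi'}-g_s^\xi$ and $q_s^{\xi'}-q_s^\xi$ have $L^1$ norm at most $C|\widetilde w_n|$. Since $t_0\le\rho$, these facts give
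\begin{equation}\label{eq:Psigood}
|\Psi_s|\one_{\Gamma_s}\le C(A+B)\,\rho\,t_0^{-2}\,(|w_s|+|\widetilde w_n|).
\end{equation}
The weight is essential here. It is what makes the second term of $\Psi_s$ small.

Let $u\in\U_{j-5}$. By \eqref{eq:Psicrude}, \eqref{eq:W} and Lemmas \ref{lem:moments} and \ref{lem:confine}(a), the quantity $\int\E^{z+\widetilde w}[|\Psi_s|\one_{\Gamma_s^c}]\,d\NN_x$ is negligible, both for the initial state $u$ and for $u+h^4\delta_y$. By \eqref{eq:crude2}, the complement of $\Gamma_s$ therefore makes a negligible contribution to \eqref{eq:particle} and to its derivative $D_y$.

The first term in \eqref{eq:particle} is bounded by $2$ and vanishes unless $w_{kh}\ne0$. Thus \eqref{eq:N} and \eqref{eq:Psigood} give
\[
|D_xF(u)|\le\frac C{t_0}\big(1+(A+B)\rho\big).
\]

Next, fix $(w,\widetilde w)$ and regard the expectations in \eqref{eq:particle} as functions of $u$. The first is twice a value function of horizon $kh$. The function $u\mapsto\E_u^{z+\widetilde w}[\Psi_s\one_{\Gamma_s}]$ is the right side of \eqref{eq:Psigood} times a value function of horizon $s$. Both have the shift $z+\widetilde w$, and $\mathcal H(t_0,j)$ covers all shifts. We may therefore differentiate \eqref{eq:particle} in $u$ by dominated convergence and apply the first bound in \eqref{eq:hyp}. With \eqref{eq:N} this gives
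\begin{align*}
|D_yD_xF(u)|&\le\frac C{t_0}\cdot\frac{A\,\omega(y)}{t_0}+\frac{C(A+B)\rho}{t_0^2}\int_{h^2}^{t_0}\frac{A\,\omega(y)}s\,ds\\
&\le\frac{CA\,\omega(y)}{t_0^2}\Big(1+(A+B)\,\rho\log\frac1h\Big).
\end{align*}
Since $\rho$ is a positive power of $h$, we have $(A+B)\rho\log(1/h)\le1$ for small $h$. This proves \eqref{eq:step2}.

\emph{Step 3: the weighted first derivative.} Let $F$ have horizon $t\in(t_0,2t_0]$, and put $\ell=t_0/L$, which is a multiple of $h$. For $nh\le\ell$, the function $F_n$ has horizon at least $t_0/2$, so it satisfies \eqref{eq:step2}. Lemma \ref{lem:hide}(b) gives, on $\U_{j-10}$,
\[
|D_yF|\le CL^{3/4}t_0^{-3/4}\rho^{-1/2}+C\Big(1+\frac AL\Big)\frac{\omega(y)}{t_0}\le C_2\Big(1+\frac AL\Big)\frac{\omega(y)}t .
\]
In the last inequality we used \eqref{eq:scales} and the smallness of $h$. Together with \eqref{eq:step2}, this proves $\mathcal H(2t_0,j-10)$, provided that
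\begin{equation}\label{eq:choice2}
L\ge2C_2,\qquad A\ge2C_2,\qquad B\ge4C_1A .
\end{equation}

\emph{Step 4: conclusion.} Choose $L$, then $A$, then $B$, so that \eqref{eq:choice1} and \eqref{eq:choice2} hold. After at most $\log_2(1/h)$ doublings we reach $\mathcal H(t_0,j)$ with $t_0\ge T$ and $j\ge j_0-10\log_2(1/h)$. For small $h$ this $j$ is at least $4$.
\end{proof}

\subsection{Existence and uniqueness in law}\label{sec:unique}
\begin{theorem}\label{thm:unique}
Under Assumptions \ref{A1}, \ref{A2} and \ref{A4}, system \eqref{eq:system} has a solution on $[0,\tau_\infty)$, and this solution is unique in law.
\end{theorem}
\begin{proof}
We first treat the truncated equation.

\emph{Existence.} Consider the schemes with shift $z=0$ started from $u_0$. By Lemma \ref{lem:moments} they are tight in the space of continuous fields as $h\to0$. Outside the idle intervals, their data differ from $(\gamma(X_s),b(X_s))$ by $O(h^{\theta/2})$ in every $L^p(\Omega)$. The idle intervals have total length $O(h)$ on bounded time intervals. Every limit point therefore solves the martingale problem of the truncated equation. Its martingale measure can be represented by white noises on an extension of the probability space.

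\emph{Uniqueness.} Let $u$ be any solution of the truncated equation with initial state $u_0$. Fix $t>0$ and a function $\Phi$ on $C(\overline E)$ that is Lipschitz for the supremum norm, with $|\Phi|\le1$. Extend it by zero to $\M$. Let $h=t/N$ with $N$ a large integer, and set
\[
F^h(\mu)=\E^0_\mu\,\Phi(X_{t+T}).
\]
This function does not depend on the solution $u$. For $n\le N$, the function $F^h_n$ is a value function of horizon at least $T$. On an extension of the probability space, draw observations $\xi=\widetilde u_n$ with law $O(u_{nh},\cdot)$. By Lemma \ref{lem:duhamel} and \eqref{eq:recursion},
\begin{align*}
&\E\big[F^h_{n+1}(u_{(n+1)h})-F^h_n(u_{nh})\,\big|\,\mathcal F_{nh}\big]\\
&\quad=\E\Big[\int_{nh}^{(n+1)h}\Big\{\big\langle b(u_s)-q_s^\xi,DH_s^\xi(u_s)\big\rangle+\tfrac12\big\langle(\gamma(u_s)-g_s^\xi)u_s,D^2H_s^\xi(u_s)\big\rangle\Big\}ds\,\Big|\,\mathcal F_{nh}\Big].
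\end{align*}
Fix $R\ge1\vee\|u_0\|_{C^\theta}$. On the event $\|u_{nh}\|_{C^\theta}\le R$, take $u^*=u_{nh}$ as the reference state. By Proposition \ref{prop:key} and Lemma \ref{lem:confine}, both derivatives of $H_s^\xi$ at $u_s$ are at most $CT^{-2}$, outside an event of negligible conditional probability. On that event we use \eqref{eq:crude}. By Lemma \ref{lem:moments}, $\|u_s-\widetilde u_n\|$ is $O(h^{\theta/2})$ in every conditional $L^p$ norm. Taking the idle interval into account, the last display is bounded in absolute value by
\[
CT^{-2}\big(h^2+h^{1+\theta/2}\big)\le Ch^{1+\theta/4}.
\]

Sum over $n$ up to $N$, or up to the first index for which $\|u_{nh}\|_{C^\theta}>R$ if that comes earlier. By Lemma \ref{lem:moments}, $|F^h_N-\Phi|\le CT^{\theta/2}$ on the ball of radius $R$ in $C^\theta$. Hence
\[
|\E\,\Phi(u_t)-F^h(u_0)|\le C_{R,t}\big(h^{\theta/4}+T^{\theta/2}\big)+C\,\Pp\Big(\sup_{s\le t}\|u_s\|_{C^\theta}>R\Big),
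\]
where the last constant is absolute. Let $h\to0$ and then $R\to\infty$. By Lemma \ref{lem:moments} the probability tends to zero, so
\[
\E\,\Phi(u_t)=\lim_{N\to\infty}F^{t/N}(u_0).
\]
The right side is a Borel function of $u_0$ that is the same for all solutions. We have $u_s\in C^\theta$ almost surely. The same argument, conditioned on $\mathcal F_s$, therefore shows that $\E[\Phi(u_{s+t})\mid\mathcal F_s]$ is this function evaluated at $u_s$. So $u$ is Markov with uniquely determined transition probabilities, and its law is unique.

\emph{Removing the truncation.} This is the usual localization for martingale problems \cite[Section 10.1]{SV}. A solution of \eqref{eq:system} stopped at $\tau_\Lambda$ can be continued as a solution of the truncated equation, because the laws just constructed depend measurably on the initial state. So its law is unique. These stopped laws are consistent in $\Lambda$, and they define a solution on $[0,\tau_\infty)$.
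\end{proof}

\subsection{Global existence}
\begin{theorem}\label{thm:global}
Under Assumptions \ref{A1}--\ref{A5}, system \eqref{eq:system} has a global solution, which is unique in law.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:unique}, we only need to show that $\tau_\infty=\infty$ almost surely. Fix a time horizon $t_*$ and a large $p$. Constants below do not depend on $\Lambda$. For $t\le t_*$, write $\|\cdot\|_{p,t}$ for the $L^p$ norm on $(0,t\wedge\tau_\Lambda)\times I$. Let $Z=(Z_i)$ be the stochastic convolutions in the mild equation, and put
\[
\mathcal G_i\psi(t)=\int_0^te^{(t-s)d_i\partial_x^2}\psi(s)\,ds .
\]
By Assumption \ref{A5}, the factorization method \cite{DPZ} gives
\begin{equation}\label{eq:Z}
\E\|Z\|_{\infty,t}^p\le C\big(1+\E\|u\|_{p,t}^p\big).
\end{equation}

\emph{Case (a).} We follow the argument of \cite{MS,Pierre}. Let $\psi_0=C(1+u_1+\dots+u_m)$, where $C\ge0$ is the constant in \eqref{TMC}, and let $\psi_k=\psi_0-f_1(u)-\dots-f_k(u)\ge0$. Since $f_k(u)=\psi_{k-1}-\psi_k$,
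\[
u_k+\mathcal G_k\psi_k=e^{td_k\partial_x^2}u_{k0}+Z_k+\mathcal G_k\psi_{k-1},
\]
and both terms on the left are nonnegative. For $k\ge2$ we have $\mathcal G_k=\mathcal G_{k-1}+(d_k-d_{k-1})\partial_x^2\mathcal G_k\mathcal G_{k-1}$. Maximal $L^p$ regularity therefore gives $\|\mathcal G_k\psi_{k-1}\|_{p,t}\le C\|\mathcal G_{k-1}\psi_{k-1}\|_{p,t}$. By induction on $k$,
\[
\|u\|_{p,t}^p\le C\big(1+\|Z\|_{p,t}^p+\|\mathcal G_1\psi_0\|_{p,t}^p\big)\le C+C\int_0^t\big(\|Z\|_{\infty,s}^p+\|u\|_{p,s}^p\big)ds .
\]
By \eqref{eq:Z} and Gr\"onwall's lemma, $\E\|u\|_{p,t_*}^p\le C$ for every large $p$. We also have
\[
\|u\|_{\infty,t_*}\le C+\|Z\|_{\infty,t_*}+C\|f(u)\|_{2,t_*}.
\]
Since $f$ grows polynomially, $\E\|u\|_{\infty,t_*}\le C$. Hence $\Pp(\tau_\Lambda\le t_*)\le C/\Lambda$.

\emph{Case (b).} Test the equations with the constant $1$. In the Dirichlet case, use instead concave functions that vanish on $\partial I$ and increase to $1$. By (M), the process $e^{-Ct}(1+|u_t|)$, stopped at $\tau_\Lambda$, is a nonnegative supermartingale. So the total mass reaches a level $K$ before time $t_*\wedge\tau_\infty$ with probability at most $C/K$. Let $K>|u_0|$, and stop all processes also when the mass reaches $K$. The bound \eqref{eq:Z} remains valid.

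Put $U=1+\|u\|_{\infty,t}$. For $\varepsilon\le1$, apply the mild equation on the interval $[(s-\varepsilon)^+,s]$. Since $\int_If_i(u)^+dx\le C_KU^{\kappa-1}$, we get
\[
U\le C+CK\varepsilon^{-1/2}+2\|Z\|_{\infty,t}+C_K\,\varepsilon^{1/2}U^{\kappa-1}.
\]
If $U\ge2CK$, choose $\varepsilon=(2CK/U)^2$. This gives $U\le C+4\|Z\|_{\infty,t}+C_KU^{\kappa-2}$. Since $\kappa<3$, in all cases
\[
U\le C_K+C\|Z\|_{\infty,t}.
\]
Now \eqref{eq:Z} and Gr\"onwall's lemma give $\E\|u\|_{\infty,t_*}^p\le C_K$. Therefore $\Pp(\tau_\Lambda\le t_*)\le C/K+C_K\Lambda^{-p}$. Let $\Lambda\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:unique} uses the strict positivity of $\gamma$ and the independence of the noises. It does not cover catalytic rates that vanish with another species, or noises shared between species. It makes no claim about pathwise uniqueness.
\end{remark}

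\end{document}
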